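\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\FF}{\mathsf F}
\newcommand{\DD}{\mathsf D}
\newcommand{\Al}{\mathsf A}
\newcommand{\Sy}{\mathsf S}
\newcommand{\hA}{\widehat{\mathsf A}}
\newcommand{\hS}{\widehat{\mathsf S}}
\newcommand{\KA}{K_{\mathsf A}}
\newcommand{\KS}{K_{\mathsf S}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\so}{\mathsf s}
\newcommand{\ra}{\mathsf r}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
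\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\ab}{ab}

\begin{document}

\title{Presentations of Topological Full Groups\\ of Minimal Groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We present by generators and relations the commutator subgroup of the topological full group of any minimal ample groupoid with comparison. This covers all minimal Cantor actions of countable amenable groups. For minimal subshifts we show that the relations of Grigorchuk and Medynets define a double cover of the group, and we find the missing relation. The comparison hypothesis cannot be omitted: for a certain free minimal action of the free group of rank two, the commutator subgroup is not generated by $3$-cycles. The same action yields a counterexample to Matui's AH conjecture.
\end{abstract}

\section{Introduction}

The topological full group of an action on the Cantor set consists of the homeomorphisms that are pieced together from finitely many elements of the acting group. The construction extends to any ample groupoid $G$ and produces a group $\FF(G)$. For a minimal subshift the commutator subgroup $\DD(G)$ of $\FF(G)$ is simple, finitely generated \cite{Matui06}, and amenable \cite{JM}. Nekrashevych \cite{Nek} extended the first two properties to minimal expansive groupoids of germs, with $\DD(G)$ replaced by the subgroup $\Al(G)$ generated by $3$-cycles. He asked whether $\Al(G)$ and $\DD(G)$ can differ for a minimal groupoid of germs.

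Less is known about relations. Grigorchuk and Medynets \cite{GM} gave a presentation of $\DD(G)$ for minimal subshifts, modelled on the finite alternating groups. Finite presentability is known for special families, such as the groups of one-sided shifts of finite type \cite{Matui15}. A recent preprint \cite{OAI} proves it for an amenable group of polygon exchanges, by building a central extension from local relations. On the homological side, Li \cite{Li} described the homology of $\FF(G)$ and $\DD(G)$ for all minimal groupoids with comparison.

Our aim is to obtain a presentation in the generality of Li's work, and to show that comparison is needed for it. The main result is Theorem \ref{ThmMain}, which is proved in Section \ref{SecRelations}.

An \emph{$n$-tower} $\cF=(F_1,\dots,F_n)$ consists of compact open bisections with a common source and disjoint ranges. A $3$-tower defines a $3$-cycle $\sigma_\cF\in\FF(G)$, and a $2$-tower defines a transposition $\tau_\cF$; see Section \ref{SecTowers}. Let $\hA(G)$ be the group with one generator $x_\cF$ for each $3$-tower and with the following relations, where $x_{ijk}$ stands for $x_{(F_i,F_j,F_k)}$:
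\begin{align}
&x_{123}=x_{231}=x_{213}^{-1},\quad x_{123}^3=1 &&\text{for every $3$-tower},\label{A1}\\
&x_{123}\,x_{134}=x_{234} &&\text{for every $4$-tower},\label{A2}\\
&x_{\cE\sqcup\cF}=x_\cE\, x_\cF &&\text{if $\cE,\cF$ have disjoint supports}.\label{A3}
\end{align}
Similarly, let $\hS(G)$ have one generator $t_\cF$ for each $2$-tower and the relations
\begin{equation}\label{S1}
t_{12}=t_{21}=t_{12}^{-1},\qquad t_{12}t_{23}t_{12}=t_{13},\qquad t_{\cE\sqcup\cF}=t_\cE\, t_\cF .
\end{equation}
These groups map onto $\Al(G)$ and onto the group $\Sy(G)$ generated by the transpositions. Denote the kernels by $\KA(G)$ and $\KS(G)$. Under a word that is trivial in $\FF(G)$ every point travels along a loop. These loops determine a class in $H_2(G)$, which we call the \emph{area} of the word (Section \ref{SecArea}).

\begin{theorem}\label{ThmMain}
Let $G$ be a minimal ample groupoid with comparison whose unit space is a Cantor set.

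(1) The map $x_\cF\mapsto\sigma_\cF$ makes $\hA(G)$ a central extension of $\DD(G)$, and there is an exact sequence
\begin{equation}\label{EqExact}
H_1(G;\Z/2)\xrightarrow{\ y\ }\KA(G)\xrightarrow{\ \area\ }H_2(G)\xrightarrow{\ \sgn\ }H_0(G;\Z/2).
\end{equation}
Here $y(c)$ is an explicit product of double transpositions.

(2) Consequently, a complete set of defining relations for $\DD(G)$ consists of (\ref{A1})--(\ref{A3}), the relators $y(c)$ for $c$ in a generating set of $H_1(G;\Z/2)$, and any set of relators whose areas generate the kernel of $\sgn$.

(3) The group $\hS(G)$ is a central extension of $\Sy(G)$, and the area is an isomorphism $\KS(G)\to H_2(G)$.
\end{theorem}

The hypotheses hold for all minimal Cantor actions of countable amenable groups, by a theorem of Glasner and Liu \cite{GL}. They also hold for minimal groupoids that are almost finite or purely infinite; see \cite[Section 2.1]{Li}. For example, a minimal action of $\Z^2$ has $H_2(G)=\Z$. In this case the local relations (\ref{A1})--(\ref{A3}) never suffice, and a single relator of non-zero area is needed in (2).

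The groups $\hA(G)$ and $\hS(G)$ are analogues of Steinberg groups. The closest predecessor of part (3) is a theorem of Sinchuk \cite{Sin}, who obtained $H_2(\Gamma)$ in the same way from the wreath product of a group $\Gamma$ with a symmetric group. From \cite{Li} we use one result, Theorem \ref{ThmLi} below.

For a minimal subshift $(\Omega,T)$ we have $H_2(G)=0$ but $H_1(G;\Z/2)=\Z/2$. The corresponding relator is absent from \cite{GM}, and it turns out to be necessary. Let $\Gamma_\Omega$ be the group defined in \cite[Theorem 1.1]{GM}. Its generators $x_U$ correspond to the cycles $U\to TU\to T^2U\to U$; the definition is recalled in Section \ref{SecSubshifts}.

\begin{theorem}\label{ThmSubshift}
Let $(\Omega,T)$ be an infinite minimal subshift with groupoid $G$. The natural map $\Gamma_\Omega\to\DD(G)$ is a non-split central extension with kernel of order two. If $\{T^iB_v:0\le i<h_v,\ 1\le v\le q\}$ is any Kakutani--Rokhlin partition with all $h_v\ge3$, then the kernel is generated by
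\begin{equation}\label{EqW}
w=\prod_{v=1}^q x_{B_v}\,x_{TB_v}\cdots x_{T^{h_v-1}B_v}.
\end{equation}
\end{theorem}

Thus the isomorphism asserted in \cite[Theorem 1.1(1)]{GM} fails as stated, and it becomes correct once the relation $w=1$ is added. The results of \cite{GM} on recursiveness and on the word problem are not affected by the addition of one relator.

It is natural to ask whether Theorem \ref{ThmMain} holds for every minimal groupoid, or at least for every free minimal action of a finitely generated group. The answer is negative. We write $G[2]$ for the product of $G$ with the full equivalence relation on two points.

\begin{theorem}\label{ThmCounter}
A free group $\Gamma$ of finite rank $k\ge2$ has a free minimal action on the Cantor set whose groupoid $G$ has the following properties.

(1) The commutator of two basis elements of $\Gamma$ is not a product of elements of finite order in $\FF(G)$. In particular, $\Al(G)\ne\DD(G)$.

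(2) For some non-empty clopen set $U$, the index map $\FF(G|_U)\to H_1(G|_U)$ is not surjective.

(3) If $k\geq4$, then $\KA(G[2])$ and $\KS(G[2])$ contain elements of infinite order, although $H_2(G[2])=0$.
\end{theorem}

Part (1) answers Nekrashevych's question. Part (2) disproves Matui's AH conjecture \cite[Conjecture 2.9]{Matui16}, which predicts an exact sequence
$$H_0(G)\otimes\Z/2\to\FF(G)_{\rm ab}\to H_1(G)\to0$$
for essentially principal minimal groupoids over the Cantor set. Li proved the conjecture under comparison \cite[Corollary E]{Li}. The first minimal actions without comparison were found by Boldrini and Prasad \cite{BP}; they include topologically free actions of the free group of infinite rank. Our proof of Theorem \ref{ThmCounter} adapts the games of Marks \cite{Marks}, played with labels in a graph of large girth as in \cite{BCG}.

We do not determine the kernel of $y$ in general, and we give no criterion for finite presentability.

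The paper is organized as follows. Section \ref{SecPrelim} fixes the terminology. Section \ref{SecGenerators} studies the generators and shows that the two kernels are central. Sections \ref{SecRelations}, \ref{SecSubshifts} and \ref{SecCounter} contain the proofs of Theorems \ref{ThmMain}, \ref{ThmSubshift} and \ref{ThmCounter}, respectively.

\section{Preliminaries}\label{SecPrelim}

\subsection{Groupoids}

All groupoids are ample, Hausdorff and second countable. The unit space of $G$ is denoted by $X$, and the source and range maps by $\so$ and $\ra$. A \emph{bisection} is always compact and open. We think of it as a partial homeomorphism that remembers its arrows. Thus two bisections \emph{agree} on a set if they have the same arrows there.

For a compact open $U\subset X$, the group $\FF(G|_U)$ consists of the bisections with source and range $U$. The group $\FF(G)$ is the union of these groups, and the elements of $\FF(G|_U)$ are said to be \emph{supported} in $U$. For the groupoid $\Gamma\ltimes X$ of a topologically free action this is the usual topological full group.

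Let $G[n]$ be the product of $G$ with the full equivalence relation on $\{1,\dots,n\}$, and let $G[\infty]=\bigcup_nG[n]$. The sets $X\times\{i\}$ are called \emph{sheets}. We identify $G$ with the restriction of $G[n]$ to the first sheet.

We use the groupoid homology of \cite{CM,Matui12}, with integer coefficients unless others are shown. The group $H_0(G;R)$ is the quotient of $C_c(X,R)$ by the relations $1_{\so(B)}=1_{\ra(B)}$. Let $\bar C_1(G;R)$ be the quotient of $C_c(G,R)$ by the relations $1_{BC}=1_B+1_C$, where $\so(B)=\ra(C)$. Then $H_1(G;R)$ is the kernel of the map $\partial\colon\bar C_1(G;R)\to C_c(X,R)$ given by $\partial 1_B=1_{\so(B)}-1_{\ra(B)}$. The \emph{index} of $g\in\FF(G)$ is the class of $1_g$ in $H_1(G)$.

Homology does not change when $G$ is restricted to a clopen set meeting every orbit, or replaced by $G[n]$ or $G[\infty]$. For an action on a compact space, $H_n(\Gamma\ltimes X;R)=H_n(\Gamma;C(X,R))$.

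\subsection{Comparison}

A \emph{copy} of a compact open set $U$ is the range of a bisection with source $U$. A minimal groupoid has \emph{comparison} if, for non-empty compact open sets $U$ and $V$, the set $V$ contains a copy of $U$ whenever $\mu(U)<\mu(V)$ for all non-zero invariant Radon measures $\mu$.

Let $X$ be a Cantor set and let $G$ be minimal. Every point has a neighborhood with any prescribed number of disjoint copies. Hence $X$ can be cut into clopen sets that are uniformly small for all invariant probability measures.

Comparison passes from $G$ to $G[\infty]$ and to its restrictions. Indeed, suppose that $U$ and $V$ lie in $n$ sheets and that $\mu(V)-\mu(U)>\varepsilon$ for all invariant probability measures $\mu$ on $X$. Cut $U$ into pieces of measure less than $\varepsilon/n$, each lying in one sheet, and place them in $V$ one at a time. This is possible because the unused part of $V$ contains a copy of its projection to $X$, and that projection has measure greater than $\varepsilon/n$. If there are no invariant measures, place the pieces in disjoint non-empty parts of $V$.

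\begin{theorem}[{\cite[Theorem F]{Li}}]\label{ThmLi}
Let $G$ be a minimal ample groupoid with comparison whose unit space has no isolated points. For non-empty compact open sets $U\subset V$ of units, the inclusions $\FF(G|_U)\to\FF(G|_V)$ and $\DD(G|_U)\to\DD(G|_V)$ induce isomorphisms in integral homology.
\end{theorem}

In degree one this gives
\begin{equation}\label{EqDcap}
\FF(G|_U)\cap\DD(G|_V)=\DD(G|_U).
\end{equation}

\subsection{Towers}\label{SecTowers}

Towers are the multisections of \cite{Nek}. Let $\cF=(F_1,\dots,F_n)$ be a tower. The common source is its \emph{base}, the sets $\ra(F_i)$ are its \emph{levels}, and their union is its \emph{support}. We identify $\cF$ with $(F_1B,\dots,F_nB)$ for every bisection $B$ whose range is the base. So we may take the base to be the first level, and then $\cE\sqcup\cF$ is defined coordinatewise when the supports are disjoint. An element $g\in\FF(G)$ acts on towers by $g\cF=(gF_1,\dots,gF_n)$.

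A permutation $\alpha\in\Sym(n)$ defines the element of $\FF(G)$ that equals $F_{\alpha(i)}F_i^{-1}$ on the $i$-th level and is trivial off the support. For $\alpha=(1\,2\,3)$ and $\alpha=(1\,2)$ we obtain $\sigma_\cF$ and $\tau_\cF$. Permutations are composed from right to left.

A bisection $B$ with $\so(B)\cap\ra(B)=\emptyset$ is called a \emph{swap}. It defines the $2$-tower $(\so(B),B)$, and we write $t_B$ and $\tau_B$ accordingly. The natural maps from $\hA(G)$ and $\hS(G)$ to $\FF(G)$ are both denoted by $\pi$.

\section{Generators}\label{SecGenerators}

In this section all orbits of $G$ are assumed to be infinite. By (\ref{A3}), generators with disjoint supports commute, and a generator is the product of its restrictions to the parts of a clopen partition of the base. By compactness, an identity that is multiplicative in a tower may therefore be checked on a small neighborhood of an arbitrary point of the base. We refer to this as \emph{shrinking} the tower. The same remarks apply to $\hS(G)$.

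\begin{lemma}\label{LemTower}
For every $n$-tower $\cF$ there are homomorphisms $x_\cF(\cdot)\colon\Alt(n)\to\hA(G)$ and $t_\cF(\cdot)\colon\Sym(n)\to\hS(G)$ sending $(i\,j\,k)$ to $x_{ijk}$ and $(i\,j)$ to $t_{ij}$, respectively.
\end{lemma}

\begin{proof}
Let $n=4$, $a=x_{123}$ and $b=x_{124}$. Relations (\ref{A1}) and (\ref{A2}) give $x_{324}=a^{-1}b$ and $x_{314}=ab^{-1}$. The relation $x_{324}x_{341}=x_{241}$ then gives $(ab)^2=1$. Since $\Alt(4)=\langle a,b\mid a^3,b^3,(ab)^2\rangle$, the claim holds for $n=4$.

In general we use Carmichael's presentation \cite{CoxM} of $\Alt(n)$, with generators $a_i=(1\,2\,i)$ and relators $a_i^3$ and $(a_ia_j)^2$, $i\neq j$. It gives a homomorphism with $a_i\mapsto x_{12i}$. The case $n=4$, applied to the levels $\{1,2,i,j\}$ and then to $\{1,i,j,k\}$, shows that it has the required value on every $3$-cycle. For $\Sym(n)$ use the Coxeter presentation.
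\end{proof}

In particular, $x_\cF\mapsto t_\cF((1\,2\,3))$ defines a homomorphism $\hA(G)\to\hS(G)$. After shrinking, a $3$-tower extends to a $5$-tower. Hence $\hA(G)$ and $\Al(G)$ are perfect.

\begin{lemma}\label{LemConj}
We have $ux_\cE u^{-1}=x_{\pi(u)\cE}$ for $u\in\hA(G)$, and $ut_\cE u^{-1}=t_{\pi(u)\cE}$ for $u\in\hS(G)$. In particular, $\KA(G)$ and $\KS(G)$ are central.
\end{lemma}

\begin{proof}
We may take $u=x_\cF$. Put $g=\sigma_\cF$, and shrink $\cE$ around a point of its base. Let $p_1,p_2,p_3$ be the corresponding points of the three levels.

Suppose first that these points lie in different $g$-orbits. Then the bisections $g^aE_i$, one for each of the distinct points $g^ap_i$, form a tower $\cT$. By (\ref{A3}), $u$ is a product of at most three generators given by subtowers of $\cT$ and of a generator whose support misses $\cT$. The identity now follows from Lemma \ref{LemTower} for $\cT$.

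In general, choose points $p_4,p_5$ in the orbit of $p_1$ whose $g$-orbits are distinct and avoid $p_1,p_2,p_3$. Use them to extend $\cE$ to a $5$-tower $\cE'$. The homomorphisms $ux_{\cE'}(\cdot)u^{-1}$ and $x_{g\cE'}(\cdot)$ agree on the cycles $(i\,4\,5)$ by the first case. These cycles generate $\Alt(5)$.

The proof for $\hS(G)$ is the same, with one auxiliary point.
\end{proof}

\begin{lemma}\label{LemSign}
The rule $t_B\mapsto[\so(B)]$ defines an epimorphism $\sgn\colon\hS(G)\to H_0(G;\Z/2)$. Its kernel is the image of $\hA(G)$.
\end{lemma}

\begin{proof}
The rule respects (\ref{S1}) and kills $\hA(G)$. The image of $\hA(G)$ is normal by Lemma \ref{LemConj}. Modulo this image, $t_B=t_C$ if the swaps $B$ and $C$ have the same source and disjoint ranges. Shrinking and comparing with a third swap, we see that the class of $t_B$ depends only on $\so(B)$.

These classes commute, because small disjoint sets are the sources of swaps with disjoint supports. They have order at most two and are additive in the source. The sets $\so(B)$ and $\ra(B)$ give the same class, and every bisection is locally a product of two swaps. We thus obtain a map from $H_0(G;\Z/2)$ to the quotient that is inverse to $\sgn$.
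\end{proof}

The next lemma uses the usual fragmentation argument; compare \cite[Section 3]{OAI}.

\begin{lemma}\label{LemAD}
If $G$ is minimal, has comparison, and $X$ is a Cantor set, then $\Al(G)=\DD(G)$.
\end{lemma}

\begin{proof}
As $\Al(G)$ is perfect, it lies in $\DD(G)$. We claim that for every non-empty clopen set $U$, each $g\in\FF(G)$ is congruent modulo $\Al(G)$ to an element supported in $U$. Applying this to two disjoint sets, we conclude that $\FF(G)/\Al(G)$ is abelian, as required.

Suppose that the complement of $Y\cup gY$ contains two disjoint copies $Y_1,Y_2$ of a clopen set $Y$. Multiplying $g$ by suitable $3$-cycles on $(gY,Y_1,Y_2)$ and on $(Y_1,Y,Y_2)$, we can make it trivial on $Y$.

If invariant measures exist, cut $X\setminus U$ into sets $Y$ with $4\mu(Y)<\mu(U)$ for all of them. Treat these sets one after another, each time working in the complement of the sets already treated. Comparison supplies $Y_1$ and $Y_2$. If there are no invariant measures, first make $g$ trivial on a small non-empty set $Y_0\subset U$. Then take $Y=X\setminus U$ and choose $Y_1,Y_2$ inside $Y_0$.
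\end{proof}

\section{Defining Relations}\label{SecRelations}

We first compute the kernels for $G[\infty]$, where unused sheets are always available. This requires neither minimality nor comparison. The extra sheets are removed in Section \ref{SecSheets}.

\subsection{Free groupoids}

Let $X$ be compact. Let $E$ be a disjoint union of countably many compact spaces $E_i$, with maps $\so,\ra\colon E\to X$ that send each $E_i$ homeomorphically onto clopen sets. Points of $E$ are called \emph{edges}. The \emph{free groupoid} $\Phi$ consists of the reduced paths of edges and inverse edges. The paths that spell a given reduced word in the letters $E_i^{\pm1}$ form a bisection.

An arrow of $\Phi[\infty]$ is a path together with an initial and a final sheet. Its \emph{length} is that of the path. The \emph{flux} $f(B)\in C_c(E,\Z)$ of a bisection $B$ of $\Phi[\infty]$ assigns to an edge the signed number of its occurrences in the arrows of $B$. The flux is a homomorphism on $\FF(\Phi[\infty])$ and vanishes on transpositions.

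\begin{proposition}\label{PropFree}
The map $\pi$ is an isomorphism of $\hS(\Phi[\infty])$ onto the group of elements of $\FF(\Phi[\infty])$ with zero flux.
\end{proposition}

\begin{proof}
Let $L$ be the group of elements all of whose arrows have length zero. It is an increasing union of finite products of symmetric groups of towers. By Lemma \ref{LemTower} it lifts isomorphically to a subgroup $\widehat L$ of $\hS(\Phi[\infty])$, and $\widehat L$ contains $t_B$ for every swap $B$ of length zero.

Call an element of $\FF(\Phi[\infty])$ \emph{short} if its arrows have length at most one. Let $\cW$ be the set of products $\lambda t_B$, where $\lambda\in\widehat L$ and $B$ is a swap, possibly empty, whose arrows are edges rather than inverse edges. The set $\cW$ generates $\hS(\Phi[\infty])$. Indeed, a swap of length $\ell\geq2$ factors through unused sheets as $B_2B_1$ with shorter $B_1$ and $B_2$, and $t_{B_2B_1}=t_{B_2}t_{B_1}t_{B_2}$.

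\smallskip\noindent\emph{Step 1: $\pi$ is injective on $\cW$.}
Let $\lambda t_B$ and $\lambda't_{B'}$ have the same image $g$. Then $\so(B)=\so(B')$ is the set of points that $g$ moves along edges, and $\ra(B)=\ra(B')$ is the set of points that it moves along inverse edges. Moreover, $g$ determines the edge that $B$ and $B'$ use at each point of the source and of the range.

Hence $B'B^{-1}$ extends to an element of $L$ that permutes only points of $\ra(B)$ using the same edge. Its lift $\mu\in\widehat L$ is a product of generators $t_C$, where each $C$ has length zero and joins such points. Conjugation by $\tau_B$ takes each $C$ to a swap of length zero. By Lemma \ref{LemConj}, $t_B\mu t_B\in\widehat L$ and $t_{B'}=\mu t_B\mu^{-1}$. Therefore $t_Bt_{B'}\in\widehat L$. So $(\lambda t_B)(\lambda't_{B'})^{-1}$ lies in $\widehat L\cap\ker\pi$, which is trivial.

\smallskip\noindent\emph{Step 2: if $\cT$ is a $k$-tower, $\gamma=(1\,2\,\cdots\,k)$, and $\pi(t_\cT(\gamma))$ is short, then $t_\cT(\gamma)\in\cW$.}
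A product of elements of $\cW$ with disjoint supports lies in $\cW$. So we may shrink $\cT$ and assume that its $i$-th bisection spells a fixed reduced word $a_i$. Then $a_1,\dots,a_k,a_1$ is a closed walk, possibly with pauses, in the Cayley tree of the free group on the letters $E_j$. It crosses each edge of the tree equally often in the two directions.

Pair every positive crossing, which starts at some $a_i$, with a negative crossing of the same edge, which starts at some $a_j$. Let $\beta$ be the product of the resulting disjoint transpositions $(i\,j)$. Then $t_\cT(\beta)=t_B$ for a swap $B$ made of edges. Also $a_{\gamma\beta(i)}=a_i$ for all $i$, so $t_\cT(\gamma\beta)\in\widehat L$. This proves the claim.

\smallskip\noindent\emph{Step 3: $\pi$ is injective.}
We use a version of Higman's linearization trick. Let $w=w_k\cdots w_1\in\ker\pi$ with $w_j\in\cW$ and $k\geq2$. All the generators involved are supported in the union $Y$ of the first $n$ sheets, for some $n$. Let $c\in\widehat L$ permute $k$ disjoint blocks of $n$ sheets cyclically, the first block being $Y$.

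For a word $u$ supported in $Y$, put $u^{(j)}=c^{j-1}uc^{1-j}$. Copies with different superscripts commute. Put $g_0=1$, $g_j=w_j\cdots w_1$, and
$$v=c\prod_{j=1}^kw_j^{(j)},\qquad d=\prod_{j=1}^kg_{j-1}^{(j)}.$$
Then $v\in\cW$, and
$$vd=c\prod_{j=1}^kg_j^{(j)}=d\,c\,w^{(k)}.$$
Since $w$ is central, $v=(dcd^{-1})w$. By Lemma \ref{LemConj}, $dcd^{-1}$ has the form $t_\cT(\gamma)$. Its image is $\pi(v)$, which is short. Step 2 gives $dcd^{-1}\in\cW$, and Step 1 then gives $v=dcd^{-1}$. Hence $w=1$.

\smallskip\noindent\emph{Step 4: the image.}
Let $f(g)=0$. Suppose that the maximal length $\ell$ of an arrow of $g$ is at least two, and let $P$ be the set where it is attained. Write $g|_P=C_2C_1$, where $C_1$ follows the first letter and ends in unused sheets. The arrows of $\tau_{C_2}g$ have length less than $\ell$. So we may assume that $g$ is short.

For each edge $e$, the element $g$ now moves as many points along $e$ as along $e^{-1}$. Matching these points in the order of their sheets gives a swap $B$ made of edges with $g\tau_B\in L$. Hence $g\in\pi(\cW)$.
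\end{proof}

\subsection{The area of a relator}\label{SecArea}

Let $G$ be any groupoid with compact unit space. Let $E$ be the disjoint union of all bisections of $G$, and let $\Phi\to G$ be the evaluation of paths. The paths that evaluate to units form a bundle of groups $N$. Its fiberwise abelianization $N^{\rm ab}$ is a $G$-sheaf. The group $M=H_0(G;N^{\rm ab})$ consists of the sections of $N^{\rm ab}$, modulo transport along bisections.

For $x\in X$, consider the graph whose vertices are the arrows of $G$ with source $x$ and whose edges are given by left multiplication by $E$. It is connected and has fundamental group $N_x$. The cellular chain complexes of these graphs form an exact sequence of $G$-sheaves
$$0\to N^{\rm ab}\to P_1\to P_0\to\Z\to0.$$
The sheaves $P_0$ and $P_1$ are induced from the unit space. So they have no higher homology, and $H_0(G;P_1)=C_c(E,\Z)$. The long exact sequences of homology \cite{CM} give Hopf's formula
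\begin{equation}\label{EqHopf}
H_2(G)=\ker\bigl(f\colon M\to C_c(E,\Z)\bigr).
\end{equation}

Let $\cN$ be the kernel of $\FF(\Phi[\infty])\to\FF(G[\infty])$. It consists of finitely supported families of sections of $N$, one for each sheet. Adding their classes defines a homomorphism $\delta\colon\cN\to M$.

Suppose that $\tau_{B_1}\cdots\tau_{B_k}=1$ in $\FF(G[\infty])$. Lift each $B_i$ to a swap $\tilde B_i$ of $\Phi[\infty]$. Then $n=\tau_{\tilde B_1}\cdots\tau_{\tilde B_k}$ lies in $\cN$ and has zero flux. The \emph{area} of the word $t_{B_1}\cdots t_{B_k}$ is $\delta(n)\in H_2(G)$. The area of a relator in the generators $x_\cF$ is that of its image in $\hS$.

\begin{theorem}\label{ThmStable}
For every ample groupoid $G$ with compact unit space, the area is a well-defined isomorphism $\KS(G[\infty])\to H_2(G)$.
\end{theorem}

\begin{proof}
Every tower of $G[\infty]$ lifts to $\Phi[\infty]$. Hence $\hS(G[\infty])$ is obtained from $\hS(\Phi[\infty])$ by identifying $t_B$ with $t_{B'}$ whenever $B$ and $B'$ have the same image in $G[\infty]$. Let $R\subset\cN$ be generated by the corresponding products $\tau_B\tau_{B'}$. It is normal in $\FF(\Phi[\infty])$. By Proposition \ref{PropFree},
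$$\hS(G[\infty])=(\ker f)/R,\qquad \KS(G[\infty])=(\cN\cap\ker f)/R.$$
In view of (\ref{EqHopf}), it remains to show that $\delta$ induces an isomorphism $\cN/R\to M$.

The element $\tau_B\tau_{B'}$ equals $n=B^{-1}B'$ on $\so(B)$ and $Bn^{-1}B^{-1}$ on $\ra(B)$. Here $n$ can be any section over $\so(B)$. Thus $\delta(R)=0$, and in $\cN/R$ every section equals its transport along any swap. Transporting to unused sheets shows that $\cN/R$ is abelian. It also shows that the class of a section of $N$ placed on one sheet does not depend on the sheet and is invariant under transport along all bisections.

Since $X$ is compact and totally disconnected, the group of sections of $N^{\rm ab}$ is the abelianization of the group of sections of $N$. So we obtain a homomorphism $M\to\cN/R$, and it is inverse to $\delta$.
\end{proof}

\subsection{Double transpositions}

Let $H$ be a groupoid with infinite orbits. A swap $B$ of $H$ with source $U$ and range $V$ gives a $6$-tower of $H[3]$. Its levels $U_i,V_i$ are the copies of $U,V$ in the sheets $i=1,2,3$. Using Lemma \ref{LemTower}, define elements of $\hA(H[3])$ by
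$$y_B=x\bigl((U_2\,U_3)(V_2\,V_3)\bigr),\qquad u_B=x\bigl((U_1\,V_1)(U_2\,U_3)\bigr).$$

\begin{proposition}\label{PropY}
The rule $1_B\mapsto y_B$ extends to a homomorphism from $\bar C_1(H;\Z/2)$ to $\hA(H[3])$. It restricts to a homomorphism $y\colon H_1(H;\Z/2)\to\KA(H[3])$. The image of $y$ dies in $\hS(H[3])$ and contains the image of $\ker(\hA(H)\to\hS(H))$.
\end{proposition}

\begin{proof}
For a compact open set $W$ of units of $H$, let $\eta_W$ be the transposition exchanging the copies of $W$ in sheets $2$ and $3$. Then $\pi(y_B)=\eta_{U\cup V}$. After a swap $C$ is shrunk, $\eta_{U\cup V}$ permutes the levels of its $6$-tower by a permutation that commutes with both double transpositions above. By Lemma \ref{LemConj}, $y_B$ commutes with $y_C$ and $u_C$. In particular, the $y_B$ generate an abelian group $Y$ of exponent at most two.

We have $y_B=y_{B^{-1}}$. If $B$, $C$ and $BC$ are swaps with $\so(B)=\ra(C)$, a computation in $\Alt(9)$ gives $y_{BC}=y_By_C$. For an arbitrary bisection $B$, define $y_B$ locally as $y_{BC}y_C$, where $\ra(C)=\so(B)$ and $\so(C)$ misses $\so(B)\cup\ra(B)$. Two choices $C$ and $C'=CD$ with disjoint sources give the same value, since both factors are multiplied by $y_D$. Any two choices can be compared locally with a third. Using $C$ for $B'$ and $BB'$, and $B'C$ for $B$, we get $y_{BB'}=y_By_{B'}$. This defines $y$ on $\bar C_1(H;\Z/2)$.

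The image of $y(c)$ in $\FF(H[3])$ is $\eta_{\partial c}$, where $\partial c$ is regarded as a set. Its image in $\hS(H[3])$ is the generator that corresponds to $\eta_{\partial c}$. Therefore $Y\cap\ker\pi=y(H_1(H;\Z/2))$, and this group dies in $\hS(H[3])$.

Finally, a $3$-tower $\cF$ of $H$ gives a $9$-tower of $H[3]$. Consider the even permutations of its levels that permute the three levels in sheet $1$ and exchange sheets $2$ and $3$ over some of the levels of $\cF$. They form a group that maps onto $\Sym(3)$, and the lift of the kernel lies in $Y$. It follows that the cosets $u_BY$ satisfy (\ref{S1}). The resulting homomorphism $\hS(H)\to\langle u_B,Y\rangle/Y$ sends the image of $x_\cF$ to $x_\cF Y$. So an element of $\hA(H)$ that dies in $\hS(H)$ is mapped into $Y\cap\ker\pi$.
\end{proof}

\subsection{Removing the extra sheets}\label{SecSheets}

Now let $G$ be as in Theorem \ref{ThmMain}. For a non-empty compact open set $U$ of units of $G[\infty]$, write $\hA(U)$, $\DD(U)$, and so on, for the groups of the restriction to $U$. By Lemmas \ref{LemConj} and \ref{LemAD}, $\hA(U)$ is a perfect central extension of $\DD(U)=\Al(U)$.

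\begin{proposition}\label{PropMorita}
If $U\subset V$, then $\KA(U)\to\KA(V)$ is an isomorphism.
\end{proposition}

\begin{proof}
The kernel of a perfect central extension is naturally a quotient of the second homology of the base group. So Theorem \ref{ThmLi} gives surjectivity.

Put $K=\KA(U)$. By Theorem \ref{ThmLi} and the universal coefficient theorem, the restriction $H^2(\DD(V);K)\to H^2(\DD(U);K)$ is bijective. Hence there is a central extension $\tilde D$ of $\DD(V)$ by $K$ in which the preimage of $\DD(U)$ is $\hA(U)$. The group $\DD(V)$ acts on $\tilde D$ by conjugation. We claim that
\begin{equation}\label{EqEquiv}
h\cdot x_\cE=x_{h\cE}\quad\text{if $h\in\DD(V)$ and both $\cE$ and $h\cE$ are supported in $U$.}
\end{equation}

Shrink $\cE$, and let $W\neq V$ be its support. Since orbits meet $U$ in infinite sets, some product of $3$-cycles supported in $U$ agrees with $h$ on $W$. By Lemma \ref{LemConj}, we may therefore assume that $h$ is trivial on $W$. Then $h\in\DD(V\setminus W)$ by (\ref{EqDcap}). This group is perfect and centralizes $\sigma_\cE$. So the homomorphism $h\mapsto(h\cdot x_\cE)x_\cE^{-1}$ from it to $K$ is trivial. This proves (\ref{EqEquiv}).

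If $h\in\DD(V)$ carries the support of a $3$-tower $\cE$ into $U$, put $\tilde x_\cE=h^{-1}\cdot x_{h\cE}$. By (\ref{EqEquiv}) this does not depend on $h$. By minimality, every finite subset of $V$ has a neighborhood that is carried into $U$ by an element of $\DD(V)$. By compactness, the bases of finitely many given towers can be cut so finely that any two of the resulting pieces are carried into $U$ simultaneously.

Hence $\tilde x$ extends multiplicatively to all $3$-towers in $V$, and it satisfies (\ref{A1})--(\ref{A3}). We obtain a homomorphism $\hA(V)\to\tilde D$ whose composition with $\hA(U)\to\hA(V)$ is the inclusion. This proves injectivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Put $H=G[\infty]$. By Proposition \ref{PropMorita} we may identify $\KA(G)$, $\KA(H)$ and $\KA(H[3])$. Proposition \ref{PropY} gives a homomorphism $y\colon H_1(G;\Z/2)\to\KA(G)$ whose image contains the kernel of $\KA(G)\to\KS(H)$.

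Choose a non-empty clopen set $U$ with three disjoint copies in $X$, so that $G|_U[3]$ embeds in $G$. The two embeddings of $G|_U[3]$ in $H[3]$, the direct one and the one through $G$, differ by an element of $\Al(H[3])$. Such an element acts trivially on $\KA(H[3])$. Since $H_1(G|_U;\Z/2)=H_1(G;\Z/2)$, the map $y$ can be computed in $G|_U[3]\subset G$. By Proposition \ref{PropY}, its image dies already in $\hS(G)$. Thus
\begin{equation}\label{EqKer}
\operatorname{im}y=\ker\bigl(\KA(G)\to\KS(G)\bigr)=\ker\bigl(\KA(G)\to\KS(H)\bigr).
\end{equation}
By Lemma \ref{LemSign}, the image of $\KA(G)$ in $\KS(H)$ is the kernel of $\sgn$ on $\KS(H)$. By Theorem \ref{ThmStable}, $\KS(H)=H_2(G)$. This proves (1), and (2) follows.

For (3) we show that $\KS(G)\to\KS(H)$ is bijective. An element of its kernel has sign zero, so it comes from $\KA(G)$. It is then trivial by (\ref{EqKer}). Given $\kappa\in\KS(H)$, choose $w\in\hS(G)$ of the same sign. By Lemma \ref{LemSign}, (\ref{EqDcap}) and Lemma \ref{LemAD},
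$$\pi(w)\in\Al(H)\cap\FF(G)=\Al(G).$$
Multiplying $w$ by an element from $\hA(G)$, we may assume that $w\in\KS(G)$. Now $\kappa w^{-1}$ has sign zero, so it comes from $\KA(G)$. Hence $\kappa$ comes from $\KS(G)$.
\end{proof}

\section{Minimal Subshifts}\label{SecSubshifts}

Let $(\Omega,T)$ be an infinite minimal subshift and let $G=\Z\ltimes\Omega$. As in \cite{GM}, fix $n$ so large that $C,TC,\dots,T^4C$ are disjoint for every cylinder set $C$ defined by a word of length at least $n$. The group $\Gamma_\Omega$ has a generator $x_C$ for each such cylinder set. Its relations are
\begin{equation}\label{GM1}
x_C^3=(x_Cx_{TC})^2=1,\qquad x_{TC}=x_{T^2C}\,x_C^{-1}\,x_{T^2C}^{-1}\,x_C,
\end{equation}
\begin{equation}\label{GM2}
x_C=\prod_{D\in\mathcal P}x_D,\qquad [x_C,x_{C'}]=1 .
\end{equation}
Here $\mathcal P$ is a partition of $C$ into such cylinder sets, and $C\cup TC\cup T^2C$ is disjoint from $C'\cup TC'\cup T^2C'$.

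By (\ref{GM2}), the element $x_U$ is well defined for every clopen set $U$ such that $U,TU,T^2U$ are disjoint. It maps to the $3$-cycle $\sigma_U$ that equals $T$ on $U\cup TU$. A \emph{$T$-tower} is a tower of the form $(\mathrm{id}|_U,T|_U,\dots,T^{m-1}|_U)$.

\begin{lemma}\label{LemGM}
The natural map $\Gamma_\Omega\to\hA(G)$ is an isomorphism.
\end{lemma}

\begin{proof}
The map exists by Lemma \ref{LemTower}. To construct its inverse we use a theorem of Vershik and Vsemirnov \cite{VV}. For $m\ge5$, the group $\Alt(m)$ is presented on the generators $a_i=(i,\,i+1,\,i+2)$ by the relations
$$a_i^3=(a_ia_{i+1})^2=1,\qquad a_{i+1}=a_{i+2}a_i^{-1}a_{i+2}^{-1}a_i,\qquad [a_i,a_j]=1\ \ (|i-j|>2).$$
So every $T$-tower of height $m\geq5$ defines a homomorphism $\Alt(m)\to\Gamma_\Omega$. These homomorphisms are compatible with cutting the base and with inclusions of $T$-towers.

After shrinking, any tower of $G$ is a subtower of a $T$-tower, and any two such ambient $T$-towers lie in a third. This defines elements $x_\cF\in\Gamma_\Omega$ satisfying (\ref{A1}) and (\ref{A2}).

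For (\ref{A3}) it remains to check that generators with disjoint supports commute. Consider two ambient $T$-towers of height $m$ with bases $U,U'$ of small diameter. There is at most one $j$ with $|j|<m$ and $T^jU\cap U'\neq\emptyset$. Cut $U$ along $T^{-j}U'$ and $U'$ along $T^jU$. Each resulting pair of $T$-towers is either disjoint or contained in a common $T$-tower. In the first case use (\ref{GM2}), and in the second use the homomorphism from the alternating group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSubshift}]
The groupoid $G$ has comparison. We have $H_2(G)=0$, and $H_1(G;\Z/2)=C(\Omega,\Z/2)^T=\Z/2$ by minimality. By Theorem \ref{ThmMain} and Lemma \ref{LemGM}, the kernel of $\Gamma_\Omega\to\DD(G)$ is central and has order at most two.

Let $\tau_U$ be the transposition that equals $T$ on $U$. Then $\sigma_U=\tau_U\tau_{TU}$, so the product (\ref{EqW}) telescopes:
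\begin{equation}\label{EqTel}
\pi(w)=\prod_v\tau_{B_v}\tau_{T^{h_v}B_v}=\tau_B^2=1,\qquad\text{where } B=\bigsqcup_vB_v=\bigsqcup_vT^{h_v}B_v.
\end{equation}

To see that $w\ne1$ we use the signature of a half-orbit, an idea that goes back to Kapoudjian \cite{Kap}; see also \cite{Cor}. Let $Q$ be the group of all permutations of $\{0,1,2,\dots\}$ modulo the finitary even ones. The class $z$ of a transposition is central in $Q$ and has order two. Fix $\omega\in\Omega$ and define elements of $Q$ by
$$\bar\tau_U=\prod_{j\ge0,\ T^j\omega\in U}(j,\,j+1),\qquad \bar\sigma_U=\prod_{j\ge0,\ T^j\omega\in U}(j,\,j+1,\,j+2).$$
The relations (\ref{GM2}) hold for the $\bar\sigma_C$. A relator in (\ref{GM1}) can be evaluated separately on the blocks $\{j,\dots,j+4\}$ with $T^j\omega\in C$. It is trivial on each block with $j\ge0$. On the block with $j<0\le j+4$, if there is one, it is a finite product of $3$-cycles. Hence $x_U\mapsto\bar\sigma_U$ defines a homomorphism $\Gamma_\Omega\to Q$.

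We have $\bar\sigma_U=\bar\tau_U\bar\tau_{TU}$ if $\omega\notin TU$, and $\bar\sigma_U=\bar\tau_U\bar\tau_{TU}z$ if $\omega\in TU$. The second case occurs for exactly one atom $U$ of the Kakutani--Rokhlin partition. The computation (\ref{EqTel}) therefore shows that $w$ maps to $z\neq1$. The extension does not split because $\Gamma_\Omega$ is perfect.
\end{proof}

\begin{remark}
The proof in \cite{GM} lifts two locally finite subgroups of $\DD(G)$ to $\Gamma_\Omega$, and takes the two lifts to agree on the intersection of these subgroups. They agree only up to the central element $w$.
\end{remark}

\section{Actions without Comparison}\label{SecCounter}

Let $\Gamma$ be free with a finite basis $S$, where $|S|\ge2$. Let $\TT$ be its Cayley tree, with an edge from $g$ to $sg$ for every $s\in S$. The group $\Gamma$ acts on $\TT$ from the right. It acts on functions on $\Gamma$ by $(\gamma y)(g)=y(g\gamma)$.

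\subsection{The action}

A coloring of $\Gamma$ is \emph{$r$-proper} if distinct elements at distance at most $r$ have different colors. Let $b_r$ be the size of a ball of radius $r$, and let $Y_r$ be the subshift of $r$-proper colorings with $b_r$ colors.

Any $r$-proper coloring with finitely many colors can be converted into a point of $Y_r$ by the \emph{greedy rule}. We run through the old colors and give each element of the current color the least new color not yet used within distance $r$. The rule is continuous and equivariant. It can also be used to complete an $r$-proper partial coloring.

The next lemma inserts a pattern along a sparse set, much as in \cite{FT}.

\begin{lemma}\label{LemStamp}
For every non-empty clopen set $U\subset Y_r$ there are $r'>r$ and a continuous equivariant map $Y_{r'}\to Y_r$ such that every orbit in its image meets $U$.
\end{lemma}

\begin{proof}
The set $U$ contains all points that agree with some $y_0\in Y_r$ on the ball of some radius $R\geq1$ about $1$. Put $r'=2R+r$. Running through the colors of $y\in Y_{r'}$, select a maximal set of elements with mutual distances greater than $r'$. For every selected $h$ and every $g$ with $|g|\le R$, give $gh$ the color $y_0(g)$. This partial coloring is $r$-proper. Complete it by the greedy rule.
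\end{proof}

We build an inverse sequence $Y_{r_1}\leftarrow Y_{r_2}\leftarrow\cdots$ with $r_1<r_2<\cdots$. We arrange that each of the countably many clopen subsets of its terms is treated at some later stage. To treat a set, apply Lemma \ref{LemStamp} to its preimage in the last term constructed. If this preimage is empty, apply the lemma to the whole of that term.

Let $X$ be the inverse limit. Every non-empty basic clopen subset of $X$ meets every orbit, so the action is minimal. It is free, because a non-trivial element of length at most $r$ fixes no point of $Y_r$. In particular, $X$ is a Cantor set. Put $G=\Gamma\ltimes X$.

\subsection{Values of games}

\begin{proposition}\label{PropValue}
There are maps $v_s\colon C(X,\Z)\to\Z$, $s\in S$, such that $v_s(0)=0$ and
\begin{gather}
v_s(\varphi)-v_s(\psi)\le\max_{x\in X}\bigl(\varphi(x)-\psi(x)\bigr),\label{V1}\\
\sum_{s\in S}\bigl(v_s(\varphi_s)-v_s(\psi_s)\bigr)\le\max_{x\in X}\sum_{s\in S}\bigl(\varphi_s(x)-\psi_s(s^{-1}x)\bigr)\label{V2}
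\end{gather}
for all $\varphi,\psi,\varphi_s,\psi_s\in C(X,\Z)$.
\end{proposition}

Note that (\ref{V1}) implies that $v_s$ is monotone and that $v_s(\varphi+n)=v_s(\varphi)+n$ for $n\in\Z$.

\begin{proof}
The conditions force $\min\varphi\le v_s(\varphi)\le\max\varphi$. By Tychonoff's theorem it suffices to satisfy them for a finite set $\Psi$ of functions containing $0$. These functions factor through one term of the inverse sequence. The image of $X$ in that term is the decreasing intersection of the images of the later terms. So there is a later term $Y_r$, with $r\geq2$, on which the finitely many maxima in (\ref{V1}) and (\ref{V2}) are the same as on $X$. We regard the elements of $\Psi$ as functions on $Y_r$.

\smallskip\noindent\emph{The labels.}
Let $q$ be a number to be specified below. By a theorem of Erd\H os and Hajnal \cite{EH}, there is a finite $2|S|$-uniform hypergraph with no cycles of length at most $r$ in which every $q$-coloring of the vertices has a monochromatic hyperedge. Inside each hyperedge draw $|S|$ disjoint directed edges, one with each label $s\in S$. Then attach branches of $\TT$, so that every vertex has an incoming and an outgoing edge with each label.

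The resulting graph $\Lambda$ has bounded degree and girth greater than $r$. In every $q$-coloring of its vertices, some color class contains an edge with each label.

Let $Y$ be the space of maps $y\colon\Gamma\to\Lambda$ such that $y(g)\to y(sg)$ is an edge labelled $s$, for all $g\in\Gamma$ and $s\in S$. Such a map sends reduced paths to non-backtracking paths. So it separates elements at distance at most $r$. Since $\Lambda$ has an $r$-proper coloring with finitely many colors, the greedy rule gives a continuous equivariant map $Y\to Y_r$. We pull our functions back to $Y$. This does not increase the maxima.

\smallskip\noindent\emph{The games.}
For $s\in S\cup S^{-1}$, let $\Gamma_s$ be the branch of $\TT$ that contains $s$ when the vertex $1$ is removed. Given a vertex $\ell$ of $\Lambda$ and a continuous function $\varphi\colon Y\to\Z$, two players build a point $y\in Y$ with $y(1)=\ell$. In round $j\geq1$, Max labels the elements of length $j$ in $\Gamma_s$, and then Min labels the other elements of length $j$. The payoff to Max is $\varphi(y)$.

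Each round offers finitely many moves, and the payoff is decided after boundedly many rounds. So the game has a value $w_s(\ell,\varphi)$, and both players have optimal strategies. The value satisfies the analogue of (\ref{V1}), and $w_s(\ell,0)=0$.

For any functions $\varphi_s$, $s\in S\cup S^{-1}$, we have
\begin{equation}\label{G1}
\sum_{s\in S\cup S^{-1}}w_s(\ell,\varphi_s)\le\sup_{y\in Y}\sum_{s\in S\cup S^{-1}}\varphi_s(y).
\end{equation}
Indeed, let the optimal strategies of Max in all these games build their branches together. In round $j$ each of them needs only the labels of length less than $j$. The outcome $y$ satisfies $\varphi_s(y)\geq w_s(\ell,\varphi_s)$ for all $s$.

For $s\in S$ put $\psi^s(y)=-\psi(s^{-1}y)$. If $\ell\to\ell'$ is an edge labelled $s$, then
\begin{equation}\label{G2}
w_s(\ell,\psi)+w_{s^{-1}}(\ell',\psi^s)\ge0 .
\end{equation}
To see this, put $y(1)=\ell$ and $y(s)=\ell'$. This is a first move of Max both in the first game, played on $y$, and in the second game, played on $sy$. Let Min play optimally in both games. In round $j$, Min labels in the first game the elements outside $\Gamma_s$ at distance $j$ from $1$. In the second game Min labels the elements of $\Gamma_s$ at distance $j$ from $s$. Each of these moves serves as the move of Max in round $j+1$ of the other game. The outcome satisfies $\psi(y)\le w_s(\ell,\psi)$ and $-\psi(y)=\psi^s(sy)\le w_{s^{-1}}(\ell',\psi^s)$. This proves (\ref{G2}).

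\smallskip\noindent\emph{Choosing the root.}
Color each vertex $\ell$ by the list of the numbers $w_s(\ell,\psi)$ and $w_{s^{-1}}(\ell,\psi^s)$, for $s\in S$ and $\psi\in\Psi$. The number of possible lists is bounded in terms of the ranges of the functions on $Y_r$, independently of $\Lambda$. We take this bound as $q$.

Choose $\ell$ in a color class that contains an edge with each label, and put $v_s(\psi)=w_s(\ell,\psi)$. Then (\ref{V1}) holds. By (\ref{G2}) and the choice of the class, $w_{s^{-1}}(\ell,\psi^s)\ge-v_s(\psi)$. Now (\ref{G1}), applied to the functions $\varphi_s$ and $\psi_s^s$, gives (\ref{V2}).
\end{proof}

\subsection{Configurations}

Fix $m\geq1$. Since $G$ is the free groupoid on the edges $x\to sx$, every $g\in\FF(G[m])$ has a flux $f(g)\in C(X,\Z)^S$. The group $H_1(G)$ is the group of cycles in $C(X,\Z)^S$, and under this identification the flux is the index. We regard $\Z^S$ as the group of constant fluxes.

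A \emph{configuration} is a locally constant map $c\colon X\times\{1,\dots,m\}\to\TT$, where $\TT$ includes the interior points of its edges. We picture a particle at each point $z=(x,i)$, which travels along the geodesic from $1$ to $c(z)$. Here $\TT$ is identified with the orbit graph of $x$ by $g\mapsto gx$.

The configurations that are constant on the pieces of a given clopen partition of the sheets form a finite power of $\TT$. Let $\cC$ be the direct limit of these spaces. It is weakly contractible. The group $\FF(G[m])$ acts on $\cC$ from the right by
$$(cg)(z)=c(gz)\,\gamma_g(z),$$
where $\gamma_g(z)\in\Gamma$ is the element by which $g$ moves $z$. The configurations that are constant on each sheet form a copy of $\TT^m$, on which $\Gamma^m\subset\FF(G[m])$ acts coordinatewise.

Let $\Sigma_m$ be the $m$-skeleton of the unit cube tiling of $\mathbb R^S$. Let $\ab\colon\TT\to\Sigma_1$ be the covering map that extends the abelianization $\Gamma\to\Z^S$.

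\begin{proposition}\label{PropP}
There is a continuous map $p\colon\cC\to\Sigma_m$ such that $p(cg)=p(c)+f(g)$ whenever $g$ has constant flux, and $p(c_1,\dots,c_m)=\sum_i\ab(c_i)$ on $\TT^m$.
\end{proposition}

\begin{proof}
For $s\in S$ and $0<t<1$, let $\varphi_{s,t}(x)$ be the signed number of particles that cross the point with parameter $t$ on the edge from $x$ to $sx$. We ignore the finitely many $t$ at which particles stop. Then $\varphi_{s,t}\in C(X,\Z)$, and we put
$$p_s(c)=\int_0^1v_s(\varphi_{s,t})\,dt .$$

For $t<t'$, the difference $\varphi_{s,t}(x)-\varphi_{s,t'}(x)$ counts the particles that stop between the two points. So $v_s(\varphi_{s,t})$ is a non-increasing integer-valued function of $t$. Exactly $m$ particles start at each vertex $x$. Therefore
$$\sum_{s\in S}\bigl(\varphi_{s,0+}(x)-\varphi_{s,1-}(s^{-1}x)\bigr)\le m .$$
By (\ref{V2}), the function $t\mapsto v_s(\varphi_{s,t})$ is constant for all but at most $m$ values of $s$. Thus at most $m$ coordinates of $p(c)$ are not integers, that is, $p(c)\in\Sigma_m$.

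Suppose that the value of $c$ on one piece of a partition moves by $\varepsilon$ along an edge. Then $\varphi_{s,t}$ changes by at most $1$ at each point, and only for $t$ in an interval of length $\varepsilon$. So $p$ is continuous by (\ref{V1}).

Passing from $c$ to $cg$ adds the $s$-component of $f(g)$ to $\varphi_{s,t}$. On $\TT^m$ all the functions $\varphi_{s,t}$ are constant. Both formulas now follow from $v_s(\varphi+n)=v_s(\varphi)+n$ and $v_s(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmCounter}]
First let $m=1$, and let $F_{\rm c}\subset\FF(G)$ be the subgroup of elements with constant flux. The tree $\TT$ is the universal cover of the wedge of circles $\Sigma_1/\Z^S$. So $p$ lifts to a map $\tilde p\colon\cC\to\TT$ that is the identity on $\TT$. Each $g\in F_{\rm c}$ determines a deck transformation $\rho(g)\in\Gamma$ with $\tilde p(cg)=\tilde p(c)\rho(g)$. This gives a homomorphism
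$$\rho\colon F_{\rm c}\to\Gamma,\qquad\text{with }\rho|_\Gamma=\mathrm{id}\ \text{ and }\ \ab\circ\rho=f .$$
Let $a,b\in S$ be distinct.

(1) An element of finite order in $\FF(G)$ has zero flux. It lies in $\ker\rho$, because $\Gamma$ is torsion-free. But $\rho([a,b])=[a,b]\neq1$.

(2) Choose a non-empty clopen set $U$ with $U\cap aU=\emptyset$. Suppose that the index map of $G|_U$ is onto $H_1(G|_U)=H_1(G)$. Then there are elements $g,h$ supported in $U$ with the constant fluxes $\ab(a)$ and $\ab(b)$. Conjugate $h$ by a transposition that exchanges $U$ and $aU$. The result $h'$ has the same flux and commutes with $g$. So $\rho(g)$ and $\rho(h')$ commute and have linearly independent images in $\Z^S$. This is impossible in a free group.

(3) Let $m=2$ and let $a,b,a',b'\in S$ be distinct. Put $u_1=([a,b],1)$ and $u_2=(1,[a',b'])$ in $\Gamma^2\subset\FF(G[2])$, where $[a,b]=aba^{-1}b^{-1}$. For $\gamma\in\Gamma$, the element $(\gamma,\gamma^{-1})$ is a product of two transpositions that exchange the two sheets. It lies in $\Al(G[2])$ by Lemma \ref{LemSign}. The product of these elements for $\gamma=a,\,b,\,(ba)^{-1}$ is $u_1$. So $u_1$, and likewise $u_2$, lies in $\Al(G[2])$.

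The map $p$ is invariant under the group $F_0$ of elements of $\FF(G[2])$ with zero flux. Since $\cC$ is weakly contractible, the Borel construction gives a homomorphism $H_2(F_0)\to H_2(\Sigma_2)$. The subgroup $\langle u_1,u_2\rangle\cong\Z^2$ acts freely on the plane in $\TT^2$ formed by the axes of the two commutators. The map $p$ sends the quotient torus homeomorphically onto the product of the boundaries of two unit squares. This is a non-zero $2$-cycle in the two-dimensional complex $\Sigma_2$, so it has infinite order in homology.

Hence there is a central extension $\tilde F$ of $F_0$ by $\Q$ in which the lifts of $u_1$ and $u_2$ do not commute. Every finite subgroup of $F_0$ lifts uniquely to $\tilde F$. Each of the relations (\ref{A1})--(\ref{S1}) takes place in a finite subgroup of $F_0$. So the lifts of finite order define homomorphisms from $\hA(G[2])$ and $\hS(G[2])$ to $\tilde F$. In either group, the commutator of preimages of $u_1$ and $u_2$ lies in $\ker\pi$ and has infinite order. Finally, $H_2(G[2])=H_2(\Gamma;C(X,\Z))=0$, because $\Gamma$ is free.
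\end{proof}

Since $H_1(G[2];\Z/2)$ is a torsion group, part (3) shows that the sequence (\ref{EqExact}) is not exact for $G[2]$. So without comparison, Theorem \ref{ThmMain} fails even if $\DD$ is replaced by $\Al$.

\end{document}
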